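\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\EE{\mathbb{E}}\def\PP{\mathbb{P}}\def\RR{\mathbb{R}}
\def\NN{\mathbb{N}}\def\BB{\mathbb{B}}
\def\cH{\mathcal{H}}\def\cS{\mathcal{S}}\def\cL{\mathcal{L}}
\def\one{\mathbf{1}}\def\bp{\mathbf{p}}
\def\ep{\epsilon}\def\la{\lambda}\def\La{\Lambda}\def\ga{\gamma}\def\al{\alpha}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Exact Hausdorff measure at all times]
{Exact Hausdorff measure at all times for\\ Fleming-Viot and super-Brownian supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

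\begin{abstract}
For the classical Fleming-Viot process with underlying Brownian motion in $\RR^d$, $d\ge2$, and for super-Brownian motion, we prove that almost surely the random measure is a constant multiple of a Hausdorff measure on its closed support simultaneously at all positive times. For super-Brownian motion this identity was known at fixed times, with an unidentified constant. We show that the constant is $\ga/16$ in the plane, where $\ga$ is the resampling or branching rate, and that in higher dimensions it is given by a blow-up threshold for the Fujita equation. As an application, both support processes are strong Markov for every $d\ge2$. To reach the Fleming-Viot process we bound the law of its $n$-sample by a polynomial multiple of the law of a Poisson sample from super-Brownian motion.
\end{abstract}
\maketitle

\section{Introduction}

The Fleming-Viot process describes the distribution of types in a large population that evolves by resampling and mutation; see Ethier and Kurtz \cite{EK} for a survey. When the mutation is Brownian motion in $\RR^d$ with $d\ge2$, the population occupies a random fractal that moves in time. Two basic questions are how large this set is and whether it determines the measure that it carries.

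Dawson and Hochberg \cite{DH} showed that the support of the classical Fleming-Viot process at a fixed time is compact and has dimension at most two. Reimers \cite{Rei} made the dimension bound uniform in time. Working with the lookdown construction of Donnelly and Kurtz \cite{DK96,DK99}, Liu and Zhou \cite{LZ1,LZ2,LZ3} obtained compactness, moduli of continuity and uniform upper bounds on the dimension for a class of $\La$-Fleming-Viot processes. Hughes and Zhou \cite{HZ} raised the question of proving for Fleming-Viot processes the exact Hausdorff measure theorems that are available for Dawson-Watanabe superprocesses.

For super-Brownian motion $Y$ these theorems are of two kinds. Put $\phi(r)=r^2\log\log(1/r)$ if $d\ge3$ and $\phi(r)=r^2\log(1/r)\log\log\log(1/r)$ if $d=2$. Perkins \cite{P88,P89} proved for $d\ge3$ that, at all times simultaneously, $Y(t)$ lies between two constant multiples of the Hausdorff $\phi$-measure on its support. His uniform bounds in the plane involve two different gauge functions. At a \emph{fixed} time, $Y(t)$ is exactly a constant multiple of this Hausdorff measure. This is due to Dawson and Perkins \cite{DP} for $d\ge3$ and to Le Gall and Perkins \cite{LP} for $d=2$. The constant comes from a zero-one law and is not identified.

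To our knowledge it has remained open, in every dimension $d\ge2$, whether the identity can fail at exceptional times; see Section III.3 of Perkins \cite{P02} for an account of the subject. The question is tied to the strong Markov property of the support, for which one wants to recover the measure from the set at a random time. Perkins \cite{P94} proved that property for $d\ge3$ by another route, the Lebesgue approximation of Tribe \cite{Tr}. In the plane Kallenberg \cite{Ka} obtained a Lebesgue approximation at fixed times. Identities that are uniform in a parameter are known for the level sets of linear Brownian motion, by Perkins \cite{P81}, and for those of the Brownian tree, by Duhalde \cite{Du}.

In this paper we show that there are no exceptional times, either for the classical Fleming-Viot process or for super-Brownian motion, in any dimension $d\ge2$. We also identify the constant. It equals $\ga/16$ for $d=2$. For $d\ge3$ it is determined by the largest multiple of the indicator of a ball from which the equation $\partial_tu=\frac12\Delta u+u^2$ of Fujita \cite{Fu} does not blow up. The strong Markov property of both support processes follows, the planar case included.

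The proof has three parts. We first find the exact exponential rate at which super-Brownian motion puts a large mass on a small set. We then show that the mass of the points with too high or too low a density, over a finite range of scales, is small outside an event whose probability decays faster than any power of the finest scale. In the plane the statement about high density has to be made conditional on a regularity property at a much coarser scale, and the condition is removed afterwards by a deterministic argument. Finally, we carry these estimates over to the Fleming-Viot process. The relation between the two processes found by Etheridge and March \cite{EM} and Perkins \cite{P92} conditions on a null event, so it does not transfer almost sure statements. We prove instead that the law of a Fleming-Viot sample of size $n$ is at most $O(n^{3/2})$ times that of a Poisson sample from super-Brownian motion, a factor that our estimates absorb.

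Two ideas are borrowed from earlier work. The use of the Palm measure to produce balls of large mass follows \cite{DP,LP}. The use of a time grid together with a modulus of continuity for the ancestral lines follows \cite{P88,P89,DIP} and, for Fleming-Viot processes, \cite{LZ2}.

Section \ref{s2} recalls the coalescent and the lookdown construction, and Section \ref{s3} collects what we need on super-Brownian motion. The main results and their corollaries appear in Section \ref{s4}. Section \ref{s5} contains the proofs of the theorems.

\section{The Fleming-Viot process and its lookdown construction}\label{s2}

We begin with some notation. Let $p_t$ be the Brownian transition density on $\RR^d$ and $P_t$ its semigroup. Write $\BB(x,r)$ for the open ball with center $x$ and radius $r$, and put $D\equiv\BB(0,1/2)$. For $A\subseteq\RR^d$, $A^r$ is its open $r$-neighborhood and $|A|$ its Lebesgue measure. The total mass of a measure $\nu$ is $\|\nu\|$. Positive constants $c$ and $C$ may change from line to line.

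\subsection{The coalescent}
Let $\La$ be a finite measure on $[0,1]$. In the $\La$-coalescent of Pitman \cite{Pi} and Sagitov \cite{Sa}, any $k$ out of $b$ blocks merge at rate $\int x^{k-2}(1-x)^{b-k}\La(dx)$. Except in Corollary \ref{cor:La} we take $\La=\ga\delta_0$ with $\ga>0$. This is Kingman's coalescent, in which each pair of blocks merges at rate $\ga$.

A \emph{history} of $[n]\equiv\{1,\dots,n\}$ on $[0,t]$ is a path $\bp$ of partitions of $[n]$ that starts from the singletons and changes at times $s_1<\dots<s_m$, $0\le m<n$, each time by a merger of two blocks. Let $N_\bp(s)$ be its number of blocks at time $s$. Let $\mathfrak m$ be the measure on histories that equals $\ga^mds_1\cdots ds_m$ for each sequence of $m$ mergers. The coalescent restricted to $[n]$ has density $\exp(-\ga\int_0^t\binom{N_\bp(s)}2ds)$ with respect to $\mathfrak m$.

\subsection{The lookdown construction}
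Particles at levels $1,2,\dots$ start from independent locations with law $\mu$ and move as independent Brownian motions. For each $i<j$, at rate $\ga$ a copy of the particle at level $i$ is inserted at level $j$, and the particles at levels $j,j+1,\dots$ move up by one. Write $X_i(t)$ for the location of the particle at level $i$. By \cite{DK99},
\[X(t)\equiv\lim_{n\to\infty}\frac1n\sum_{i=1}^n\delta_{X_i(t)}\]
defines the \emph{classical Fleming-Viot process with resampling rate $\ga$}, a continuous strong Markov process. For $f\in C_b^2(\RR^d)$,
\begin{equation}\label{mp}
\<X(t),f\>-\frac12\int_0^t\<X(s),\Delta f\>ds
\end{equation}
is a continuous martingale whose quadratic variation grows at rate at most $\ga\<X(t),f^2\>$.

For fixed $t$, the $X_i(t)$ are i.i.d.\ with law $X(t)$ given $X(t)$, and their genealogy is Kingman's coalescent. View a history $\bp$ as a forest with $n$ leaves and $N_\bp(t)$ roots. Run Brownian motion along it from independent root locations with law $\mu$, and let $G_\bp f$ be the expectation of $f$ evaluated at the $n$ leaves. Then for Borel $f\ge0$,
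\begin{equation}\label{dual}
\EE f(X_1(t),\dots,X_n(t))=\int\exp\Big(-\ga\int_0^t\binom{N_\bp(s)}2ds\Big)G_\bp f\;\mathfrak m(d\bp).
\end{equation}

\subsection{Ancestors}
For $s<t$ let $N^{s,t}$ be the number of ancestors at time $s$ of the particles alive at time $t$. These ancestors occupy the lowest levels, and $N^{s,t}$ is nonincreasing in $t$. The next lemma is contained in Theorem 4.1 and the proof of Theorem 4.3 of \cite{LZ2}.

\begin{lemma}\label{ancX}
Let $0<t_0<T$. Almost surely $\bigcup_{t_0\le t\le T}\supp X(t)$ is bounded, and there is a random $\theta>0$ with the following property. For all rational $0<s<s'$ and all $t\in[s',T]$ with $t-s\le\theta$, every point of $\supp X(t)$ is within distance $C\sqrt{(t-s)\log(1/(t-s))}$ of $\{X_i(s):i\le N^{s,s'}\}$.
\end{lemma}

\section{Super-Brownian motion and its clusters}\label{s3}

\emph{Super-Brownian motion with branching rate $\ga$} is the continuous strong Markov process $Y$ of finite measures on $\RR^d$ such that, for bounded $f\ge0$,
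\begin{equation}\label{loglap}
\EE_\mu e^{-\<Y(t),f\>}=e^{-\<\mu,v(t)\>},\qquad \partial_tv=\frac12\Delta v-\frac\ga2v^2,\quad v(0)=f.
\end{equation}
It also has the martingale property stated in (\ref{mp}). In the rest of this section $\ga=2$. General references are \cite{LG,P02}.

\subsection{Clusters and ancestors}
Under $\PP_\mu$, $Y(t)$ is the sum of the points of a Poisson process with intensity $\int\mu(dx)\NN_x(Y(t)\in\cdot\,)$, where $\NN_x$ is the canonical measure. The law of $r^{-2}Y(r^2t)(r\,\cdot)$ under $r^2\NN_{rx}$ is that of $Y(t)$ under $\NN_x$. We have $\NN_x(Y(t)\ne0)=1/t$, and together with Theorem 3.3 of \cite{DIP} this gives
\begin{equation}\label{hit}
\NN_x\big(Y(t)(\BB(x,r)^c)>0\big)\le Ct^{-1}e^{-cr^2/t},\qquad r,t>0.
\end{equation}
The counterpart of Lemma \ref{ancX} comes from the cluster decomposition and the modulus of continuity of the historical process; see Section III.1 of \cite{P02}.

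\begin{lemma}\label{ancY}
Let $\xi_{s,n}$ be the point measure of the locations at time $s$ of the ancestors of $Y(s+1/n)$. Given $Y(s)$, it is Poisson with intensity $nY(s)$. Let $0<t_0<T$. Almost surely $\bigcup_{t_0\le t\le T}\supp Y(t)$ is bounded, and there is a random $\theta>0$ such that for all rational $s>0$, all $n$ and all $t\le T$ with $1/n\le t-s\le\theta$, every point of $\supp Y(t)$ is within distance $C\sqrt{(t-s)\log(1/(t-s))}$ of an atom of $\xi_{s,n}$.
\end{lemma}

Let $W$ be a Brownian motion from $0$ and let $\{(\sigma_j,\nu_j)\}$ be an independent Poisson process with intensity $2\,d\sigma\,\NN_0(Y(\sigma)\in\cdot\,)$. Put
\[Z(t)\equiv\sum_{\sigma_j\le t}\nu_j(\,\cdot-W(\sigma_j)),\]
so that $\EE\|Z(t)\|=2t$. The Palm formula of \cite[Section 4.1]{DP}, with the ancestral line read backwards from its endpoint, states that for Borel $F\ge0$,
\begin{equation}\label{palm}
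\NN_x\Big[\int Y(t)(dy)\,F\big(Y(t)(y+\cdot\,)\big)\Big]=\EE F(Z(t)).
\end{equation}

\subsection{Exponential moments}
For a bounded Borel set $U$ put $u_k^U(t,x)\equiv\NN_x[Y(t)(U)^k]/k!$. These functions satisfy
\begin{equation}\label{rec}
u_1^U(t)=P_t\one_U,\qquad u_k^U(t)=\sum_{i=1}^{k-1}\int_0^tP_{t-s}\big(u_i^U(s)u_{k-i}^U(s)\big)ds.
\end{equation}
For $\la>0$, the function $u^{\la,U}\equiv\sum_{k\ge1}\la^ku_k^U$ is the minimal $[0,\infty]$-valued solution of
\begin{equation}\label{mild}
u(t)=\la P_t\one_U+\int_0^tP_{t-s}\big(u(s)^2\big)ds,
\end{equation}
and
\begin{equation}\label{expmom}
\EE_\mu e^{\la Y(t)(U)}=\exp\<\mu,u^{\la,U}(t)\>.
\end{equation}
Induction along the Picard iteration for (\ref{mild}) gives the two bounds
\begin{align}
u^{\la,U}(t)&\le\la\Big(1-\la\int_0^t\|P_s\one_U\|_\infty ds\Big)^{-1}P_t\one_U,\label{small}\\
u^{\la,U}(t)&\le\la\exp\Big(\int_0^t\|u^{\la,U}(s)\|_\infty ds\Big)P_t\one_U,\label{gron}
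\end{align}
the first one as long as the expression in parentheses is positive.

\section{Exact Hausdorff measure of the supports}\label{s4}

\subsection{Main results}
For small $r>0$ let
\[\phi(r)\equiv\begin{cases}r^2\log(1/r)\log\log\log(1/r),&d=2,\\ r^2\log\log(1/r),&d\ge3.\end{cases}\]
Near $0$ this function is increasing and $\phi(r)/r^2$ is decreasing. The \emph{Hausdorff $\phi$-measure} of $A\subseteq\RR^d$ is
\[\cH^\phi(A)\equiv\lim_{\eta\to0}\inf\Big\{\sum_i\phi(\diam U_i):A\subseteq\bigcup_iU_i,\ \diam U_i\le\eta\Big\}.\]
If only balls are allowed in the covers, we obtain the measure $\cS^\phi\ge\cH^\phi$.

Put $\kappa_2\equiv8$. For $d\ge3$ let $\kappa_d$ be the supremum of those $\la>0$ for which the solution of
\begin{equation}\label{fujita}
\partial_tu=\frac12\Delta u+u^2,\qquad u(0)=\la\one_D,
\end{equation}
stays bounded on every finite time interval. Recall that $D$ is the ball of diameter one. We shall see that $4(d-2)\le\kappa_d<\infty$.

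\begin{theorem}\label{thX}
Let $d\ge2$ and let $X$ be the classical Fleming-Viot process with resampling rate $\ga$ and any initial value. Then almost surely, for all $t>0$ and all Borel sets $A\subseteq\RR^d$,
\begin{equation}\label{main}
X(t)(A)=\frac{\ga}{2\kappa_d}\,\cH^\phi\big(A\cap\supp X(t)\big).
\end{equation}
The same holds with $\cS^\phi$ in place of $\cH^\phi$.
\end{theorem}

\begin{theorem}\label{thY}
Let $d\ge2$ and let $Y$ be super-Brownian motion with branching rate $\ga$ and any finite initial measure. Then almost surely, for all $t>0$ and all Borel sets $A\subseteq\RR^d$,
\[Y(t)(A)=\frac{\ga}{2\kappa_d}\,\cH^\phi\big(A\cap\supp Y(t)\big).\]
The same holds with $\cS^\phi$ in place of $\cH^\phi$.
\end{theorem}

\subsection{A comparison of samples}
The following inequality links the two processes.

\begin{theorem}\label{thS}
Let $X$ and $Y$ have rate $\ga=2$ and start from the same probability measure $\mu$. Fix $t>0$ and $n\ge1$. Given $Y(t)$, let $\xi$ be a Poisson point measure with intensity $nY(t)$. Then for every measurable set $\mathcal A$ of finite point measures,
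\[\PP\Big(\sum_{i=1}^n\delta_{X_i(t)}\in\mathcal A\Big)\le e^{1+t/4}\sqrt n\,(1+nt)\,\PP(\xi\in\mathcal A).\]
\end{theorem}

\subsection{Some corollaries}
For a compact set $K$ let $\Psi(K)$ be the measure $\frac\ga{2\kappa_d}\cH^\phi(\,\cdot\cap K)$ if this is finite, and the zero measure otherwise.

\begin{corollary}
For $d\ge2$, the compact-set-valued processes $(\supp X(t))_{t>0}$ and $(\supp Y(t))_{t>0}$ are strong Markov. More precisely, if $\tau$ is a stopping time for $X$ with values in $(0,\infty)$, then the conditional law of $\supp X(\tau+\cdot\,)$ given the past at $\tau$ is the law of the support process with initial measure $\Psi(\supp X(\tau))$. The same is true for $Y$.
\end{corollary}

\begin{proof}
Let $F$ be compact. When it is computed with open covers, the infimum in the definition of $\cH^\phi(F\cap K)$ is upper semicontinuous in $K$ for the Hausdorff metric. Hence $\Psi$ is Borel. By Theorem \ref{thX}, $X(\tau)=\Psi(\supp X(\tau))$ almost surely, and we apply the strong Markov property of $X$. For $Y$ we use Theorem \ref{thY}.
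\end{proof}

\begin{corollary}\label{cor:La}
Let $X$ be a $\La$-Fleming-Viot process with underlying Brownian motion in $\RR^d$, $d\ge2$. Suppose that $\ga\equiv\La(\{0\})>0$ and $\int_{(0,1]}x^{-2}\La(dx)<\infty$. Then almost surely the times $t>0$ at which (\ref{main}) fails are exactly the jump times of $X$. At all other positive times, $O\cap\supp X(t)$ has positive finite $\cH^\phi$-measure, and thus dimension two, for every open set $O$ that meets the support.
\end{corollary}

\begin{proof}
The jumps occur at the points of a Poisson process of finite rate. Between them $X$ is a classical Fleming-Viot process started from its current state, so Theorem \ref{thX} applies. At a jump time $X(t)$ has an atom, whereas $\cH^\phi$ has none.
\end{proof}

\begin{remark}
We make no claim when $\int_{(0,1]}x^{-2}\La(dx)=\infty$. The proof of Theorem \ref{thS} relies on all mergers being binary.
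\end{remark}

\section{Proofs of Theorems \ref{thX}--\ref{thS}}\label{s5}

If $Y$ has rate $\ga$, then $(2/\ga)Y$ has rate $2$. If $X$ has rate $\ga$, then the image of $X(2t/\ga)$ under $x\mapsto\sqrt{\ga/2}\,x$ has rate $2$, and this dilation multiplies $\cH^\phi$ and $\cS^\phi$ by $\ga/2$. We may therefore assume throughout that $\ga=2$.

\subsection{Comparison of samples}

\begin{proof}[{\bf Proof of Theorem \ref{thS}}]
Let $v(s)\equiv n/(1+ns)$, the solution of (\ref{loglap}) with $f=n$. We claim that for Borel $f\ge0$ on $(\RR^d)^n$,
\begin{equation}\label{dualY}
\EE\big[e^{-n\|Y(t)\|}\<Y(t)^{\otimes n},f\>\big]
=e^{-v(t)}\int\exp\Big(-2\int_0^tN_\bp(s)v(s)ds\Big)G_\bp f\;\mathfrak m(d\bp).
\end{equation}
It suffices to take $f=f_1\otimes\dots\otimes f_n$ with nonnegative $f_i\in C_b^2$. For nonempty $J\subseteq[n]$ put
\[w_J(s,x)\equiv\NN_x\Big[e^{-n\|Y(s)\|}\prod_{i\in J}\<Y(s),f_i\>\Big].\]
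Apply (\ref{loglap}) to $n+\sum_i\theta_if_i$ and differentiate in the $\theta_i$ at $0$. The left side of (\ref{dualY}) is then seen to equal $e^{-v(t)}\sum_{\mathcal P}\prod_{J\in\mathcal P}\<\mu,w_J(t)\>$, where $\mathcal P$ runs over the partitions of $[n]$, and
\[\partial_sw_J=\frac12\Delta w_J-2vw_J+2\sum_{\{J_1,J_2\}}w_{J_1}w_{J_2}.\]
Here the sum is over unordered partitions of $J$ into two blocks, $w_{\{i\}}(0)=f_i$, and $w_J(0)=0$ if $J$ is not a singleton. Iterating Duhamel's formula gives a factor $2\,ds$ for each merger and killing at rate $2v(s)$ for each block. This is (\ref{dualY}).

For every $N$ we have $2Nv-N(N-1)\le(v+1/2)^2$, and
\[v(t)+\int_0^t(v(s)+1/2)^2ds=n+\log(1+nt)+t/4.\]
Comparing the integrands in (\ref{dual}) and (\ref{dualY}), we get
\[\EE f(X_1(t),\dots,X_n(t))\le(1+nt)e^{n+t/4}\,\EE\big[e^{-n\|Y(t)\|}\<Y(t)^{\otimes n},f\>\big].\]
Take $f(x_1,\dots,x_n)=\one_{\mathcal A}(\sum_i\delta_{x_i})$. The last expectation becomes $n!\,n^{-n}\PP(\xi\in\mathcal A,\|\xi\|=n)$. Since $n!\,e^nn^{-n}\le e\sqrt n$, the theorem follows.
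\end{proof}

\subsection{Sharp estimates for the mass of a small set}
We often use that for $0<\theta'<\theta$,
\begin{equation}\label{elem}
ze^{\theta'z}\le C(\theta,\theta')(e^{\theta z}-1),\qquad z\ge0.
\end{equation}

\begin{lemma}\label{mix}
For $k\ge1$ and $t>0$, $u_k^D(t,\cdot)$ is a mixture, with a finite mixing measure, of the functions $p_v(\cdot-z)$ with $v\in[t/k,t]$ and $z\in D$.
\end{lemma}

\begin{proof}
This is clear for $k=1$. We have
\begin{equation}\label{gauss}
p_v(x-z)p_{v'}(x-z')=p_{v+v'}(z-z')\,p_{v''}(x-z''),
\end{equation}
where $1/v''=1/v+1/v'$ and $z''$ lies between $z$ and $z'$. If $v\in[s/i,s]$ and $v'\in[s/(k-i),s]$, then $v''\in[s/k,s]$ and $v''+t-s\in[t/k,t]$. Now use (\ref{rec}) and induction.
\end{proof}

The next lemma concerns solutions of (\ref{fujita}) below the threshold. Decay results of this kind are familiar for semilinear heat equations (see \cite{QS}), and inequality (\ref{kaplan}) below is classical (see \cite{We}). We include a proof of the form that we need.

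\begin{lemma}\label{high}
Let $d\ge3$. Then $4(d-2)\le\kappa_d<\infty$. If $\la<\kappa_d$, then $u^{\la,U}(t)\le C(\la)P_t\one_U$ for all $t>0$ and all Borel $U$ with $\diam U\le1$. If $\la>\kappa_d$, then $\int u^{\la,D}(R,x)dx=\infty$ for some $R\ge1$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the supremum of those $\la$ for which $u^{\la,D}(t)$ is integrable for every $t$. Since $\int_0^\infty\|P_s\one_D\|_\infty ds=1/(4(d-2))$, (\ref{small}) gives $\kappa\ge4(d-2)$. With $\la_0\equiv2(d-2)$ it also gives
\begin{equation}\label{h1}
\|u_k^D(t)\|_\infty\le C\la_0^{-k}(1+t)^{-d/2}.
\end{equation}

Let $\la_1<\kappa$, and fix $s\ge0$, $t>0$ and $x$. The function $g(\sigma)\equiv P_{t-\sigma}u^{\la_1,D}(s+\sigma)(x)$ is finite on $[0,t)$. By (\ref{mild}) and Jensen's inequality, $g(\sigma)\ge g(0)+\int_0^\sigma g^2$. This forces $g(0)\le1/t$, that is,
\begin{equation}\label{kaplan}
P_tu^{\la_1,D}(s)\le1/t.
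\end{equation}
Taking $s=0$ shows that $\kappa<\infty$. For $v\ge t/k$ we have $p_v\le(k+1)^{d/2}p_{v+t}$. Hence Lemma \ref{mix} and (\ref{kaplan}) yield
\begin{equation}\label{h2}
u_k^D(t)\le(k+1)^{d/2}P_tu_k^D(t)\le(k+1)^{d/2}\la_1^{-k}t^{-1}.
\end{equation}
Given $\la<\la_1$, choose $\theta\in(0,1)$ with $\la<\la_0^\theta\la_1^{1-\theta}$. The weighted geometric mean of (\ref{h1}) and (\ref{h2}) gives
\[\sum_k\la^k\|u_k^D(t)\|_\infty\le Ct^{\theta-1}(1+t)^{-\theta d/2},\]
which is integrable over $(0,\infty)$ because $d>2$.

If $\diam U\le1$, then $|U|\le|D|$ by the isodiametric inequality. By (\ref{rec}), $u_k^U(t,x)$ is a sum of integrals of products of factors $p_s(x-y)$, $p_s(y-y')$ and $\one_U(y)$, where $y,y'$ are variables of integration. By the rearrangement inequality of Brascamp, Lieb and Luttinger \cite{BLL}, such an integral does not decrease when every factor is replaced by its symmetric decreasing rearrangement. Thus $u_k^U(t,x)\le u_k^D(t,0)$, and (\ref{gron}) gives $u^{\la,U}(t)\le C(\la)P_t\one_U$ for every $\la<\kappa$.

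In particular $\kappa\le\kappa_d$. Conversely, a solution of (\ref{fujita}) that is bounded on finite time intervals is integrable by (\ref{gron}). So $\kappa=\kappa_d$. The last assertion follows because $\int u^{\la,D}(t,x)dx$ is nondecreasing in $t$.
\end{proof}

\begin{lemma}\label{plane}
Let $d=2$ and $0<\theta<1$. For all large $R$ and $\la\equiv16\theta/\log R$ we have $u^{\la,D}(R)\le C(\theta)\la\,p_{2R}$.
\end{lemma}

\begin{proof}
Fix $\ep\in(0,1/4)$ with $\theta(1+\ep)^3<1-2\ep$. For $z\in D$ we have $|x-z|^2\ge|x|^2/(1+\ep)-1/(4\ep)$. We can therefore fix $s_0\ge2$ such that $P_{s_0}\one_D\le(1+\ep)^2|D|\,p_{s_1}$, where $s_1\equiv(1+\ep)s_0$. As $|D|=\pi/4$, (\ref{small}) shows that for large $R$,
\[u^{\la,D}(s_0)\le m_1p_{s_1},\qquad m_1\equiv4\pi\theta(1+\ep)^3/\log R.\]
Put $\beta\equiv1/(4\pi(1-2\ep))$, and for $s_1\le s\le2R$ define
\[m(s)\equiv\Big(\frac1{m_1}-\beta\log\frac s{s_1}\Big)^{-1},\qquad
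q_s\equiv\frac1{4\pi}\int_\ep^{1/2}p_{(1-y)s}\frac{dy}y.\]
By the choice of $\ep$, $0<m\le C\la$. Moreover $m'=\beta m^2/s$ and $q_s\le Cp_s$. From the identities $(\partial_s-\frac12\Delta)p_{(1-y)s}=(y/s)\partial_yp_{(1-y)s}$ and $p_s^2=p_{s/2}/(4\pi s)$ we get
\[\Big(\partial_s-\frac12\Delta\Big)q_s=p_s^2-\frac{p_{(1-\ep)s}}{4\pi s}\ge p_s^2-\frac{p_s}{4\pi(1-\ep)s}.\]
Hence $w(s)\equiv m(s)p_s+m(s)^2q_s$ satisfies
\[\Big(\partial_s-\frac12\Delta\Big)w\ge m^2p_s^2+\frac{cm^2p_s}s,\qquad w^2\le m^2p_s^2+\frac{Cm^3p_s}s.\]
For large $R$ the function $m$ is small, so $w$ is a bounded supersolution of the equation in (\ref{fujita}). By comparison, $u^{\la,D}(R)\le w(R+s_1-s_0)\le C\la p_{2R}$.
\end{proof}

For lower bounds we use a size-biased mass. Let $V_R$ be a random variable with law
\[\PP(V_R\in\cdot\,)=\frac1{|D|}\int\NN_x\big[Y(R)(D);\,Y(R)(D)\in\cdot\,\big]dx.\]
Translation invariance and (\ref{palm}) give
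\[|D|\,\PP(V_R>z)=\EE\,\big|\{y\in D:Z(R)(y+D)>z\}\big|.\]
By scaling it follows that for all $r,z>0$,
\begin{equation}\label{oneball}
\PP\big(Z(Rr^2)(B)>zr^2\text{ for some open ball $B\ni0$ of diameter $r$}\big)\ge\PP(V_R>z).
\end{equation}
From now on $L$ ranges over $\cL\equiv\{2^j:j\ge1\}$.

\begin{lemma}\label{tail}
{\rm(i)} Let $d\ge3$ and $0<b<1/\kappa_d$. There are $R\ge1$ and $\eta>0$ such that $\PP(V_R>b\log L)\ge L^{\eta-1}$ for infinitely many $L\in\cL$.

{\rm(ii)} Let $d=2$ and $\theta>1$. There is $c>0$ such that $\PP(16V_R>z\log R)\ge ce^{-\theta z}$ for all large $R$ and all $0\le z\le\log\log R$.
\end{lemma}

\begin{proof}
(i) Choose $\la>\kappa_d$ and $\eta>0$ with $\la b<1-\eta$. Since $e^z-1\le ze^z$, Lemma \ref{high} gives $R\ge1$ with $\EE e^{\la V_R}=\infty$. This expectation would be finite if $\PP(V_R>bj\log2)<2^{-(1-\eta)j}$ for all large $j$.

(ii) Put $M_k(t)\equiv\int u_k^D(t,x)dx$ and fix an integer $K$. By Lemma \ref{mix} and (\ref{gauss}), for $1\le i<k\le K$,
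\[\int u_i^D(s,x)u_{k-i}^D(s,x)dx\ge\frac{e^{-K/(2s)}}{4\pi s}M_i(s)M_{k-i}(s).\]
Let $\tau(t)\equiv\int_0^te^{-K/(2s)}(4\pi s)^{-1}ds$. Induction in (\ref{rec}) gives $M_k(t)\ge|D|^k\tau(t)^{k-1}$ for $k\le K$. Also $4\pi\tau(R)\ge\log(R/K)-1/2$ for $R\ge K$. Put $V\equiv16V_R/\log R$ and take $K=k+1$. Since $\EE V_R^k=(k+1)!\,M_{k+1}(R)/|D|$, for large $R$ and $1\le k\le3\log\log R$ we obtain
\[\EE V^k\ge k!\Big(1-\frac{\log(k+1)+1/2}{\log R}\Big)^k\ge\frac12\Big(\frac ke\Big)^k.\]

Fix $\ep\in(0,1/2)$ with $1+\ep\le\theta(1-\ep)$. Choose $\theta'<1$ so close to $1$ that
\[\varrho\equiv\sup\{xe^{1-\theta'x}:x\ge0,\ |x-1|\ge\ep\}<1.\]
By Lemma \ref{plane} and (\ref{elem}), $\EE e^{\theta'V}\le C$ for large $R$. Therefore
\[\EE\big[V^k;|V-k|\ge\ep k\big]\le C(\varrho k/e)^k\le\tfrac14(k/e)^k\]
for $k\ge k_0(\ep)$. Subtracting, we find that $\PP(V>(1-\ep)k)\ge\frac14e^{-k}(1+\ep)^{-k}\ge\frac14e^{-(1+\ep)k}$. It remains to take $k=k_0\vee\lceil z/(1-\ep)\rceil$.
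\end{proof}

\subsection{Thick points and thin points}
Let $\nu$ be a finite measure, let $\al>0$, and let $l\le l'$ be large. We define two sets.
\begin{itemize}
\item The set $\Theta(\nu;\al,l,l')$ of \emph{thick points} is the union of all open sets $U$ such that $\diam U\le r$ and $\nu(U)>\al\phi(r)$ for some $r\in[e^{-l'},e^{-l}]$.
\item The set $\Gamma(\nu;\al,l,l')$ of \emph{thin points} consists of the points that lie in no open ball $B$ with $\diam B\in[e^{-l'},e^{-l}]$ and $\nu(B)>\al\phi(\diam B)$.
\end{itemize}
The set of pairs $(x,\nu)$ with $x$ thick is open and the set of pairs with $x$ thin is closed, so all the quantities below are measurable.

Fix $0<b<1/\kappa_d<a$. Constants may depend on $a$ and $b$. For large $L\in\cL$ put
\[h\equiv L^{-10},\qquad\omega\equiv\sqrt{\log\log L},\qquad b_L\equiv(\log L)^{-3},\]
and
\begin{gather*}
\Theta_L(\nu)\equiv\Theta(\nu;a,L/3,L),\\
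\Gamma_L(\nu)\equiv\Gamma(\nu;b,\sqrt L,L/8),\qquad
\Gamma'_L(\nu)\equiv\Gamma(\nu;b_L,L/2,L).
\end{gather*}
In the next two lemmas we abbreviate $Y(h)$ to $Y$.

\begin{lemma}\label{thick}
There is $\eta>0$ such that, for all large $L$ and every finite measure $\mu$ with
\begin{equation}\label{spread}
\sup_z\mu(\BB(z,\sqrt h))\le hL\omega,
\end{equation}
we have $\EE_\mu Y(\Theta_L(Y))\le\|\mu\|(\log L)^{-1-\eta}$.
\end{lemma}

\begin{proof}
By (\ref{spread}), both $\mu*p_h$ and $\mu*p_{2h}$ are bounded by $Ch^{1-d/2}L\omega$.

\emph{The case $d\ge3$.} Choose $\ep>0$ and $\la'<\la<\kappa_d$ such that $a_1\equiv a(1+\ep)^{-5}$ satisfies $\la'a_1>1$. Let $\rho$ range over the $O(L)$ integer powers of $1+\ep$ in $[e^{-L},(1+\ep)^2e^{-L/3}]$. Partition $\RR^d$ into cubes of diameter $\ep\rho/(2+2\ep)$, and let $\mathcal U_\rho$ be the family of those unions of cubes that have diameter at most $\rho$. Each point belongs to at most $C$ members of $\mathcal U_\rho$.

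Consider an open set and a number $r$ as in the definition of $\Theta_L(Y)$, and take $\rho\in[(1+\ep)r,(1+\ep)^2r]$. The cubes that meet the open set form a member $U$ of $\mathcal U_\rho$, and $Y(U)>a_1\rho^2\log L$ if $L$ is large. For any $U\in\mathcal U_\rho$, Lemma \ref{high}, (\ref{expmom}) and scaling give
\[\log\EE_\mu e^{\la Y(U)/\rho^2}\le C\rho^{-2}\<\mu,P_h\one_U\>\le C\rho^{d-2}h^{1-d/2}L\omega\le1.\]
Hence by (\ref{elem}),
\[\EE_\mu\big[Y(U);Y(U)>a_1\rho^2\log L\big]\le CL^{-\la'a_1}\<\mu,P_h\one_U\>.\]
Summing over $U$ and $\rho$ gives $\EE_\mu Y(\Theta_L(Y))\le C\|\mu\|L^{1-\la'a_1}$, which is more than we need.

\emph{The case $d=2$.} A sum over scales is now too costly, and we use a maximal inequality instead. Since $a>1/8$, we can choose $\ep\in(0,1)$ and $\theta'<\theta<1$ with
\[\beta\equiv8a\theta'(1-\ep)^2/(1+2\ep)>1.\]
The interval $[L/3,L]$ is covered by a bounded number of intervals $[l,(1+\ep)l]$ with $l\in[L/3,L]$. So it is enough to treat $\Theta\equiv\Theta(Y;a,l,(1+\ep)l)$. Put
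\[\rho\equiv e^{-(1+2\ep)l},\qquad g(y)\equiv\frac{Y(y+\rho D)}{|\rho D|},\qquad
\al\equiv\frac{4a}\pi(1-\ep)\,l\log\log L,\]
and $\tilde g\equiv g\one_{\{g>(1-\ep)\al\}}$. Note that $Y(A)\le\int_{A^\rho}g$ for every Borel set $A$.

Let $U$ and $r$ be as in the definition of $\Theta$, and put $m\equiv\pi(r+2\rho)^2/4$. The isodiametric inequality gives $|U^\rho|\le m$. For large $L$ we also have $\int_{U^\rho}g>a\phi(r)\ge\al m$. Thus $\int_{U^\rho}\tilde g\ge\ep\al m$. As $U^\rho\subseteq\BB(y,2r)$ for $y\in U^\rho$, the Hardy-Littlewood maximal function of $\tilde g$ is at least $\ep\al/16$ on $U^\rho$, and hence on $\Theta^\rho$. The weak type inequality gives $\al|\Theta^\rho|\le C\int\tilde g$. Consequently,
\begin{equation}\label{HL}
Y(\Theta)\le\int_{\Theta^\rho}g\le\al|\Theta^\rho|+\int\tilde g\le C\int\tilde g.
\end{equation}

Let $R\equiv h/\rho^2$, so that $L/3\le\log R\le2(1+2\ep)l$. By Lemma \ref{plane}, (\ref{expmom}) and scaling,
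\[\log\EE_\mu\exp\Big(\frac{4\pi\theta g(y)}{\log R}\Big)\le\frac{C\,\mu*p_{2h}(y)}{\log R}\le C\omega.\]
Using (\ref{elem}) and $e^z-1\le ze^z$, we get
\begin{align*}
\EE_\mu\tilde g(y)&\le Ce^{C\omega}\exp\Big(-\frac{4\pi\theta'(1-\ep)\al}{\log R}\Big)\mu*p_{2h}(y)\\
&\le Ce^{C\omega}(\log L)^{-\beta}\mu*p_{2h}(y).
\end{align*}
Since $e^{C\omega}=(\log L)^{o(1)}$ and $\beta>1$, the result follows from (\ref{HL}).
\end{proof}

\begin{lemma}\label{thin}
There is an infinite set $\cL_b\subseteq\cL$ such that, for all $L\in\cL_b$ and every finite measure $\mu$,
\[\EE_\mu Y(\Gamma_L(Y))\le\|\mu\|(\log L)^{-5},\qquad\EE_\mu Y(\Gamma'_L(Y))\le\|\mu\|L^{-5}.\]
\end{lemma}

\begin{proof}
Let $\Gamma(\cdot)=\Gamma(\,\cdot\,;\al,l,l')$ denote either $\Gamma_L$ or $\Gamma'_L$. A point that is thin for $Y$ is thin for each cluster of $Y$. So (\ref{palm}) gives
\[\EE_\mu Y(\Gamma(Y))\le\|\mu\|\,\PP(0\in\Gamma(Z(h))).\]
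Take $l=l_0<l_1<\dots<l_I\le l'$ and $R_1,\dots,R_I$ such that
\[l_i-l_{i-1}\ge10\log L,\qquad0\le\log R_i\le2(l_i-l_{i-1})-10\log L.\]
Put
\[r_i\equiv e^{-l_i},\qquad s_i\equiv r_i^2L^{-10},\qquad z_i\equiv1+\al(1+4/L)^2\phi(r_i)/r_i^2.\]
Then $s_i<R_ir_i^2\le s_{i-1}\le h$. Let $E_i$ be the event that some open ball of diameter $(1+2/L)r_i$ contains $W(s_i)$ and receives mass greater than $(z_i-1)r_i^2$ from $Z(R_ir_i^2)-Z(s_i)$. This event depends only on the increments of $W$ and on the Poisson points in the time interval $(s_i,s_{i-1}]$. Hence $E_1,\dots,E_I$ are independent.

By Markov's inequality,
\[\PP(|W(s_i)|\ge r_i/L)+\PP(\|Z(s_i)\|\ge r_i^2)\le CL^{-8}.\]
So (\ref{oneball}) gives $\PP(E_i)\ge\PP(V_{R_i}>z_i)-CL^{-8}$. If $E_i$ occurs and $|W(s_i)|<r_i/L$, then the concentric ball of diameter $(1+4/L)r_i$ shows that $0\notin\Gamma(Z(h))$. Since $I\le L$, we conclude that
\begin{equation}\label{windows}
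\PP(0\in\Gamma(Z(h)))\le CL^{-7}+2e^{-\Sigma},\qquad\Sigma\equiv\sum_{i=1}^I\PP(V_{R_i}>z_i).
\end{equation}
Fix $b^*\in(b,1/\kappa_d)$. It remains to choose the $l_i$ and $R_i$.

Let $d\ge3$. For both sets take $l_i=l+10i\log L$ and $I=\lfloor L/(100\log L)\rfloor$, and let $R_i=R$ be given by Lemma \ref{tail}(i) for $b^*$. Then $z_i\le b^*\log L$ for large $L$. Hence $\Sigma\ge cL^\eta/\log L$ along an infinite set of values of $L$, the same for both sets.

Let $d=2$ and $\Gamma=\Gamma_L$. Choose $M>4$ and $\theta>1$ such that $\eta\equiv1-8b^*\theta/(1-2/M)$ is positive. Take $l_i=M^i\sqrt L$, $I=\lfloor\log L/(3\log M)\rfloor$ and $\log R_i=2(1-2/M)l_i$. For large $L$,
\[\frac{16z_i}{\log R_i}\le\frac{8b^*}{1-2/M}\log\log L\le\log\log R_i,\]
and Lemma \ref{tail}(ii) gives $\Sigma\ge c(\log L)^\eta$.

Let $d=2$ and $\Gamma=\Gamma'_L$. Take $I=\lfloor(\log L)^2\rfloor$, $l_i=L/2+iL/(2I)$ and $\log R_i=L/(2I)$. Then $16z_i\le\log R_i$ for large $L$, and Lemma \ref{tail}(ii) gives $\Sigma\ge c(\log L)^2$.

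In each case (\ref{windows}) implies the stated bound once $L$ is large.
\end{proof}

\subsection{Concentration at a fixed time}
Call a finite measure $\nu$ \emph{$L$-good} if it has the following three properties.
\begin{itemize}
\item[(G1)] $\nu(\BB(z,r))\le r^2\log^3(1/r)$ for all $z$ and all $r\in[e^{-L},e^{-L/3}]$.
\item[(G2)] If $\sup_z\nu(\BB(z,\sqrt h))\le hL$, then
\[\nu(\Theta_L(\nu))\le\frac{1+\|\nu\|}{\log L\,(\log\log L)^2}.\]
\item[(G3)] If $L\in\cL_b$, then
\[\nu(\Gamma_L(\nu))\le\frac{1+\|\nu\|}{(\log L)^4},\qquad\nu(\Gamma'_L(\nu))\le\frac{1+\|\nu\|}{L^4}.\]
\end{itemize}

Fix $0<t_0<T$ and a compactly supported initial measure $\mu$. We say that events indexed by $L$ hold with \emph{overwhelming probability} (w.o.p.) if, for every $K$, their complements have probability $O(e^{-KL})$ uniformly in any further indices. An intersection of $e^{O(L)}$ such events again holds w.o.p.

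\begin{proposition}\label{good}
Uniformly in $t\in[t_0,T]$, w.o.p.\ $Y(t)$ is $L$-good, has mass at most $L^2$ and is carried by $[-L,L]^d$.
\end{proposition}

\begin{proof}
By (\ref{hit}), $Y(t)$ is carried by $[-L,L]^d$ w.o.p. Write $\mu'\equiv Y(t-h)$. The total mass has an exponential moment that is bounded on $[0,T]$, so $\|Y(t)\|\vee\|\mu'\|\le L^2$ w.o.p. From $\EE[e^{-\|Y(t)\|/h}\mid\mu']=e^{-\|\mu'\|/(2h)}$ and Markov's inequality we also get that w.o.p.
\begin{equation}\label{masses}
\|\mu'\|\le2+2\|Y(t)\|.
\end{equation}

Let $B$ be a ball of small radius $r$. Then $\|P_s\one_B\|_\infty\le1\wedge(Cr^2/s)$. Applying (\ref{expmom}) and (\ref{small}) with $\la=c/(r^2\log(1/r))$ we obtain
\begin{equation}\label{crude}
\PP\big(Y(t)(B)>z\,r^2\log(1/r)\big)\le Ce^{-cz},\qquad z>0.
\end{equation}
There is a family of $e^{O(L)}$ balls such that every ball in (G1) that meets $[-L,L]^d$ lies in a member of the family with at most four times its radius. So (\ref{crude}), with $z$ of order $L^2$, shows that (G1) holds w.o.p. Partition $\RR^d$ into cubes $Q$ of side $\ell\equiv L^{-4}$. With $z$ of order $L^2/\log L$, (\ref{crude}) shows that w.o.p.
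\begin{equation}\label{cells}
Y(t)(Q)\le L^{-6}\quad\text{for all }Q.
\end{equation}

Now condition on $\mu'$ and assume that $\|\mu'\|\le L^2$. By the branching property, $Y(t)=\sum_QY^Q$, where the $Y^Q$ are the states at time $h$ of independent super-Brownian motions started from the restrictions of $\mu'$ to the cubes. Let $\hat Y$ be the sum over $Q$ of the restrictions of $Y^Q$ to $Q^\ell$. Since $\ell^2/h=L^2$, (\ref{hit}) shows that $\hat Y\ne Y(t)$ has conditional probability at most $Ce^{-cL^2}$.

Let $A$ stand for one of $\Theta_L,\Gamma_L,\Gamma'_L$, and put
\[F_Q\equiv\hat Y(Q\cap A(\hat Y))\wedge L^{-6},\qquad m_A\equiv\EE_{\mu'}\big[Y(h)(A(Y(h)))\big].\]
The Cauchy-Schwarz inequality on $\{\hat Y\ne Y(t)\}$ shows that the conditional mean of $\sum_QF_Q$ is at most $m_A+L^{-6}$ for large $L$. All sets in the definition of $A$ have diameter at most $e^{-\sqrt L}<\ell$. Hence $F_Q$ depends only on those $Y^{Q'}$ with $\mathrm{dist}(Q,Q')<2\ell$, and the cubes split into $5^d$ classes within each of which the $F_Q$ are conditionally independent. Let $F$ be the sum of the $F_Q$ over one class. Since $e^x\le1+2x$ on $[0,1]$,
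\[\EE\big[e^{L^6F}\mid\mu'\big]\le\exp\big(2L^6\,\EE[F\mid\mu']\big).\]
So $F$ exceeds $2\EE[F\mid\mu']+L^{-9/2}$ with conditional probability at most $e^{-L^{3/2}}$. Together with (\ref{cells}) this proves that w.o.p.
\begin{equation}\label{conc}
Y(t)(A(Y(t)))\le2m_A+CL^{-9/2}.
\end{equation}

For large $L$, (\ref{masses}), (\ref{conc}) and Lemma \ref{thin} imply (G3). If $\mu'$ satisfies (\ref{spread}), then Lemma \ref{thick} gives (G2) in the same way. If it does not, let $B$ be the first ball of radius $\sqrt h$ with rational center such that $\mu'(B)>hL\omega$. The solution of (\ref{loglap}) with $f=\one_B/h$ is at most $1/h$, so at time $h$ it is at least $e^{-1}P_h\one_B/h$, which is at least $c/h$ on $B$. Therefore
\[\PP\big(Y(t)(B)\le hL\mid\mu'\big)\le e^{L-cL\omega}.\]
As $\omega\to\infty$, in this case the hypothesis of (G2) fails w.o.p., so that (G2) holds again.
\end{proof}

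\subsection{A deterministic criterion}
Let $d_P$ be the Prokhorov metric on finite measures. If $d_P(\nu,\nu')<\sigma$, then $\nu(A)\le\nu'(A^\sigma)+\sigma$ for all Borel $A$, and likewise with $\nu$ and $\nu'$ interchanged.

\begin{lemma}\label{stab}
Let $l\le l'$ with $l$ larger than an absolute constant. Let $\al,\al'>0$ satisfy $\al-\al'\ge(1+\al')e^{-l}$, and suppose that $d_P(\nu,\nu')<\sigma\le e^{-3l'}$. Then
\[\Theta(\nu;\al,l,l')^\sigma\subseteq\Theta(\nu';\al',l-1,l'),\qquad
\Gamma(\nu;\al',l-1,l')^\sigma\subseteq\Gamma(\nu';\al,l,l').\]
\end{lemma}

\begin{proof}
Let $r\in[e^{-l'},e^{-l}]$, $\diam U\le r$ and $\nu(U)>\al\phi(r)$. Then $\diam U^\sigma\le r+2\sigma\le e^{1-l}$. Since $\sigma\le r^3$,
\[\nu'(U^\sigma)>(\al-r)\phi(r)\ge\al'(1+r)\phi(r)\ge\al'\phi(r+2\sigma).\]
This gives the first inclusion. For the second, apply the same computation to a ball $U$, with $\nu$ and $\nu'$ interchanged. It shows that a point at distance less than $\sigma$ from the complement of $\Gamma(\nu';\al,l,l')$ is not in $\Gamma(\nu;\al',l-1,l')$.
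\end{proof}

For $L\in\cL$ put
\[\delta\equiv e^{-4L},\qquad n\equiv\lceil e^{20dL}\rceil.\]

\begin{proposition}\label{crit}
Let $\nu$ be a finite measure with support $S$. Suppose that for every large $L\in\cL$ there are an $L$-good measure $\nu_L$ and a finite point measure $\xi_L=\sum_i\delta_{x_i}$ such that
\begin{equation}\label{approx}
d_P(\nu,\nu_L)<\delta,\qquad d_P(\xi_L/n,\nu_L)<\delta,\qquad S\subseteq\bigcup_i\BB(x_i,L/\sqrt n).
\end{equation}
Then $\nu(A)\le a\,\cH^\phi(A\cap S)$ for all Borel sets $A$, and $b\,\cS^\phi(S)\le\|\nu\|$.
\end{proposition}

\begin{proof}
Note that $\|\nu_L\|\le\|\nu\|+1$. We first remove the hypothesis in (G2). For small $r$ choose $L\in\cL$ with $2r\in[e^{-L},e^{-L/3}]$. By (G1),
\[\nu(\BB(z,r))\le\nu_L(\BB(z,2r))+\delta\le5r^2\log^3(1/r).\]
This holds for all $z$ and all small $r$. Returning to an arbitrary large $L$, we deduce that
\[\nu_L(\BB(z,\sqrt h))\le\nu(\BB(z,2\sqrt h))+\delta\le Ch\log^3L\le hL.\]
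So the conclusion of (G2) holds for $\nu_L$.

Let $a'>a$. By Lemma \ref{stab}, for large $L$,
\[\nu\big(\Theta(\nu;a',L/2,L)\big)\le\nu_L(\Theta_L(\nu_L))+\delta\le\frac C{\log L\,(\log\log L)^2}.\]
The right side is summable over $\cL$. Hence the union $O_k$ of the sets $\Theta(\nu;a',L/2,L)$ over $L\ge2^k$ satisfies $\nu(O_k)\to0$. Every nonempty open set $U$ of small enough diameter either lies in $O_k$ or has $\nu(U)\le a'\phi(\diam U)$. Since $\cH^\phi$ can be computed with open covers, $\nu(A)\le a'\cH^\phi(A\cap S)+\nu(O_k)$. Letting $k\to\infty$ and $a'\downarrow a$ proves the first assertion.

For the second, let $0<b'<b$ and let $r_0>0$ be small. Let $H$ be the set of $x\in S$ such that $\nu(B)\le b'\phi(\diam B)$ for all open balls $B\ni x$ of diameter at most $r_0$. We show that $\cS^\phi(H)=0$. For large $L\in\cL_b$ split $H$ into
\[H_2\equiv H\cap\Gamma(\nu;b_L/2,L/2-1,L),\qquad H_1\equiv H\setminus H_2.\]
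With $\sigma\equiv e^{-3L/8}$, Lemma \ref{stab} gives
\begin{equation}\label{incl}
H^\sigma\subseteq\Gamma_L(\nu_L),\qquad H_2^{2\delta}\subseteq\Gamma'_L(\nu_L).
\end{equation}

Each point of $H_1$ lies in an open ball $B$ of diameter at most $e^{1-L/2}$ with $\nu(B)>b_L\phi(\diam B)/2$. By Vitali's covering lemma there are disjoint such balls $B_i$ whose five-fold enlargements cover $H_1$. Each $B_i^\delta$ lies in $H^\sigma$. By (\ref{incl}) and (G3),
\[\sum_i\phi(5\diam B_i)\le\frac{50}{b_L}\,\nu\Big(\bigcup_iB_i\Big)\le\frac{50}{b_L}\big(\nu_L(\Gamma_L(\nu_L))+\delta\big)\le\frac C{\log L}.\]
The set $H_2$ is covered by the balls $\BB(x_i,L/\sqrt n)$ with $x_i\in H_2^\delta$. By (\ref{approx}), (\ref{incl}) and (G3), their number is at most
\[n\big(\nu_L(\Gamma'_L(\nu_L))+\delta\big)\le CnL^{-4}.\]
Each of them contributes $\phi(2L/\sqrt n)\le CL^3(\log L)/n$. Both covering sums tend to $0$ as $L\to\infty$ in $\cL_b$, so $\cS^\phi(H)=0$.

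Let $r_0\downarrow0$ along a sequence. Up to an $\cS^\phi$-null set, $S$ coincides with the set $S'$ of its points that lie in arbitrarily small closed balls $B$ with $\nu(B)>b'\phi(\diam B)$. By Vitali's lemma for fine covers \cite[Section 1.5.1]{EG}, there are disjoint such balls $B_i$, with diameters as small as we like, such that for every $m$ the set $S'$ is covered by $B_1,\dots,B_m$ and the five-fold enlargements of the remaining balls. Since $\sum_i\phi(\diam B_i)\le\|\nu\|/b'$, letting $m\to\infty$ gives $\cS^\phi(S')\le\|\nu\|/b'$. Finally let $b'\uparrow b$.
\end{proof}

\subsection{Passage to all times}

\begin{proof}[{\bf Proof of Theorems \ref{thX} and \ref{thY}}]
By Lemmas \ref{ancX} and \ref{ancY} and the Markov property at positive rational times, we may assume that the initial measure $\mu$ is deterministic and compactly supported. Let $\Xi$ denote either $X$ or $Y$. We show that almost surely $\Xi(t)$ satisfies the hypothesis of Proposition \ref{crit} for every $t\in[2t_0,T]$.

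For a time $s$ in the grid $n^{-1}\mathbb Z\cap[t_0,T]$ put
\[\xi(s)\equiv\sum_{i=1}^n\delta_{X_i(s)}\ \text{ if }\Xi=X,\qquad\xi(s)\equiv\xi_{s,n}\ \text{ if }\Xi=Y.\]
The grid has $e^{O(L)}$ points. By the Borel-Cantelli lemma, a property that holds w.o.p.\ at each grid time almost surely holds at all grid times once $L$ is large.

\emph{Step 1: Sampling and time increments.} For large $L$ there are at most $e^{5dL}$ smooth functions $f_j\ge0$, with supports of diameter less than $\delta/4$ and with $\|\Delta f_j\|_\infty\le C\delta^{-2}$, such that $\sum_jf_j\le1$ with equality on $[-L,L]^d$. Put $\ep\equiv e^{-(5d+5)L}$. Suppose that $\nu$ and $\nu'$ are carried by $[-L,L]^d$ and that $|\<\nu-\nu',f_j\>|\le2\ep$ for all $j$. Summing over those $f_j$ whose support meets a given set, we see that $d_P(\nu,\nu')<\delta/3$.

Note that $n\ep^2\ge e^{10L}$. Given $\Xi(s)$, the points of $\xi(s)$ form an i.i.d.\ sample or a Poisson sample. By Bernstein's inequality, w.o.p.
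\[|\<\xi(s)/n-\Xi(s),f_j\>|\le\ep\quad\text{for all }j.\]
As long as the total mass is at most $L^2$, the drift of $\<\Xi(\cdot),f_j\>$ over $[s,s+4/n]$ is at most $C\delta^{-2}L^2/n\le\ep$, and its martingale part has quadratic variation at most $8L^2/n$ there. The probability that the mass stays below $L^2$ while this martingale moves by more than $\ep$ is therefore at most $2\exp(-n\ep^2/(16L^2))$.

Almost surely the total masses and the supports are bounded on compact subintervals of $(0,\infty)$. Hence almost surely, for all large $L$, all grid times $s$ and all $t\in[s,s+4/n]$,
\begin{equation}\label{st1}
d_P(\xi(s)/n,\Xi(s))<\delta/3,\qquad d_P(\Xi(t),\Xi(s))<\delta/3.
\end{equation}

\emph{Step 2: Good measures.} Let $\mathcal A_L$ be the set of finite point measures $\xi$ such that $d_P(\xi/n,\nu)<\delta/3$ for some $L$-good $\nu$. It is open, hence measurable. By Proposition \ref{good} and the sampling estimate of Step 1, a Poisson point measure with intensity $nY(s)$ belongs to $\mathcal A_L$ w.o.p. Apply Theorem \ref{thS} to the complement of $\mathcal A_L$. The factor there is $e^{O(L)}$, so $\sum_{i\le n}\delta_{X_i(s)}$ also belongs to $\mathcal A_L$ w.o.p. Thus for both processes, almost surely
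\begin{equation}\label{st2}
\xi(s)\in\mathcal A_L\quad\text{for all large $L$ and all grid times $s$}.
\end{equation}

\emph{Step 3: Covering the support.} The time $T_n$ that the coalescent needs to come down to $n$ blocks is a sum of independent exponential variables with rates $k(k-1)$, $k>n$. As $(1-x)^{-1}\le e^{2x}$ on $[0,1/2]$, we have $\EE e^{n^2T_n/2}\le e^n$. Hence
\[\PP(N^{s,s+3/n}>n)=\PP(T_n>3/n)\le e^{-n/2}.\]
Moreover $\sqrt{(4/n)\log(n/4)}=o(L/\sqrt n)$. By Lemmas \ref{ancX} and \ref{ancY}, almost surely, for all large $L$, all grid times $s$ and all $t\le T$ with $3/n\le t-s\le4/n$,
\begin{equation}\label{st3}
\supp\Xi(t)\subseteq\big(\supp\xi(s)\big)^{L/\sqrt n}.
\end{equation}

\emph{Step 4: Conclusion.} Fix an outcome for which (\ref{st1})--(\ref{st3}) hold, and let $t\in[2t_0,T]$. For each large $L$ choose a grid time $s$ with $3/n\le t-s\le4/n$. Let $\xi_L\equiv\xi(s)$, and let $\nu_L$ be a good measure provided by (\ref{st2}). Then (\ref{approx}) holds for $\nu=\Xi(t)$, and Proposition \ref{crit} applies.

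Now let $a\downarrow1/\kappa_d$, $b\uparrow1/\kappa_d$, $t_0\downarrow0$ and $T\uparrow\infty$ along sequences. We find that almost surely, for all $t>0$ and with $S\equiv\supp\Xi(t)$,
\[\kappa_d\,\Xi(t)\le\cH^\phi(\,\cdot\cap S)\le\cS^\phi(\,\cdot\cap S),\qquad\cS^\phi(S)\le\kappa_d\|\Xi(t)\|.\]
The three measures on the left are ordered and have the same finite total mass. They are therefore equal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, A general rearrangement inequality for multiple integrals, \emph{J. Funct. Anal.} 17 (1974), 227--237.

\bibitem{DH} D. A. Dawson and K. J. Hochberg, Wandering random measures in the Fleming-Viot model, \emph{Ann. Probab.} 10 (1982), 554--580.

\bibitem{DIP} D. A. Dawson, I. Iscoe and E. A. Perkins, Super-Brownian motion: path properties and hitting probabilities, \emph{Probab. Theory Related Fields} 83 (1989), 135--205.

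\bibitem{DP} D. A. Dawson and E. A. Perkins, Historical processes, \emph{Mem. Amer. Math. Soc.} 93 (1991), no. 454.

\bibitem{DK96} P. Donnelly and T. G. Kurtz, A countable representation of the Fleming-Viot measure-valued diffusion, \emph{Ann. Probab.} 24 (1996), 698--742.

\bibitem{DK99} P. Donnelly and T. G. Kurtz, Particle representations for measure-valued population models, \emph{Ann. Probab.} 27 (1999), 166--205.

\bibitem{Du} X. Duhalde, Uniform Hausdorff measure of the level sets of the Brownian tree, arXiv:1407.5563.

\bibitem{EM} A. Etheridge and P. March, A note on superprocesses, \emph{Probab. Theory Related Fields} 89 (1991), 141--147.

\bibitem{EK} S. N. Ethier and T. G. Kurtz, Fleming-Viot processes in population genetics, \emph{SIAM J. Control Optim.} 31 (1993), 345--386.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

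\bibitem{Fu} H. Fujita, On the blowing up of solutions of the Cauchy problem for $u_t=\Delta u+u^{1+\alpha}$, \emph{J. Fac. Sci. Univ. Tokyo Sect. I} 13 (1966), 109--124.

\bibitem{HZ} T. Hughes and X. Zhou, Instantaneous support propagation for $\La$-Fleming-Viot processes, arXiv:2203.02415.

\bibitem{Ka} O. Kallenberg, Some local approximations of Dawson-Watanabe superprocesses, \emph{Ann. Probab.} 36 (2008), 2176--2214.

\bibitem{LG} J.-F. Le Gall, \emph{Spatial Branching Processes, Random Snakes and Partial Differential Equations}, Birkh\"auser, 1999.

\bibitem{LP} J.-F. Le Gall and E. A. Perkins, The Hausdorff measure of the support of two-dimensional super-Brownian motion, \emph{Ann. Probab.} 23 (1995), 1719--1747.

\bibitem{LZ1} H. Liu and X. Zhou, The compact support property for the $\La$-Fleming-Viot process with underlying Brownian motion, \emph{Electron. J. Probab.} 17 (2012), no. 73.

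\bibitem{LZ2} H. Liu and X. Zhou, Some support properties for a class of $\La$-Fleming-Viot processes, arXiv:1307.3990.

\bibitem{LZ3} H. Liu and X. Zhou, Exact modulus of continuities for $\La$-Fleming-Viot processes with Brownian spatial motion, arXiv:2206.08840.

\bibitem{P81} E. A. Perkins, The exact Hausdorff measure of the level sets of Brownian motion, \emph{Z. Wahrsch. Verw. Gebiete} 58 (1981), 373--388.

\bibitem{P88} E. A. Perkins, A space-time property of a class of measure-valued branching diffusions, \emph{Trans. Amer. Math. Soc.} 305 (1988), 743--795.

\bibitem{P89} E. A. Perkins, The Hausdorff measure of the closed support of super-Brownian motion, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989), 205--224.

\bibitem{P92} E. A. Perkins, Conditional Dawson-Watanabe processes and Fleming-Viot processes, in \emph{Seminar on Stochastic Processes, 1991}, Birkh\"auser, 1992.

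\bibitem{P94} E. A. Perkins, The strong Markov property of the support of super-Brownian motion, in \emph{The Dynkin Festschrift}, Birkh\"auser, 1994, 307--326.

\bibitem{P02} E. A. Perkins, Dawson-Watanabe superprocesses and measure-valued diffusions, in \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1999)}, Lecture Notes in Math. 1781, Springer, 2002.

\bibitem{Pi} J. Pitman, Coalescents with multiple collisions, \emph{Ann. Probab.} 27 (1999), 1870--1902.

\bibitem{QS} P. Quittner and P. Souplet, \emph{Superlinear Parabolic Problems}, Birkh\"auser, 2007.

\bibitem{Rei} M. Reimers, A new result on the support of the Fleming-Viot process, proved by nonstandard construction, \emph{Stochastics Stochastics Rep.} 44 (1993), 213--223.

\bibitem{Sa} S. Sagitov, The general coalescent with asynchronous mergers of ancestral lines, \emph{J. Appl. Probab.} 36 (1999), 1116--1125.

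\bibitem{Tr} R. Tribe, A representation for super Brownian motion, \emph{Stochastic Process. Appl.} 51 (1994), 207--219.

\bibitem{We} F. B. Weissler, Existence and non-existence of global solutions for a semilinear heat equation, \emph{Israel J. Math.} 38 (1981), 29--40.

\end{thebibliography}

\end{document}
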